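\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}_s}
\newcommand{\Hs}{\mathcal{H}^s_0(\Omega)}
\newcommand{\Ls}{(-\Delta)^s}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cone}{\mathcal{C}}

\begin{document}

\title[Maximum principles for orders slightly above two]
{Necessary and sufficient conditions for strong maximum principles for fractional Laplacians of order slightly above two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all bounded Lipschitz domains on which the Dirichlet problem for $(-\Delta)^s$ satisfies the maximum principle for $s>1$ close to $1$. They are the connected ones whose principal Dirichlet eigenfunction vanishes at the boundary to an order less than two, uniformly over points and scales. In particular, the principle holds on every connected $C^1$ domain, and it holds on a polygon if and only if all interior angles exceed $\pi/2$. The proof passes from an approximate strong maximum principle on macroelements to an exact one on the whole domain by a quantitative connectivity argument.
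\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Much of the qualitative theory of elliptic equations depends on the fact that a nonnegative source produces a nonnegative solution. Comparison arguments, monotone iterations, and the simplicity of the principal eigenvalue all derive from it. For operators of order at most two this fact is usually insensitive to the domain. For higher orders it is not, as the long history of the clamped plate problem shows~\cite{GGS}.

This article concerns the transition between the two regimes for the powers $\Ls$ of the Laplacian, with solutions required to vanish outside a bounded open set $\Omega\subset\R^n$. For $0<s\le1$ the maximum principle holds on every such set. For $1<s<2$ the interaction between any two distinct points has the wrong sign. The Green function is nevertheless positive on balls, by the extension of Boggio's formula due to Dipierro and Grunau~\cite{DG} and to Abatangelo, Jarohs, and Salda\~na~\cite{AJSball}, and also on half-spaces~\cite{ADFJS}. In the other direction, for each $s\in(1,2)$ the principle fails on disconnected sets, on domains with a sufficiently thin neck~\cite{AJSloss}, and on sufficiently eccentric ellipsoids~\cite{AJSell}.

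In the connected counterexamples the domain is chosen after $s$. They therefore leave open what happens on a \emph{given} domain: is the maximum principle lost as soon as $s$ exceeds $1$, or does it persist for a while? To our knowledge, balls were the only bounded Lipschitz domains on which it was known to hold for even one $s\in(1,2)$. Convergence of solutions as $s\to1$ does not answer the question, since the range of $s$ must not depend on the source. A similar difficulty occurs for plates under high tension, where the thresholds obtained in~\cite{CT,ES} depend on the load.

Our main contribution, Theorem~\ref{thm:main}, answers the question for all bounded Lipschitz sets in all dimensions $n\ge2$. The principle either holds for all $s>1$ close to $1$ or fails for all of them. It holds precisely when $\Omega$ is connected and a vanishing order $\lambda(\Omega)$, defined in terms of the ordinary Laplacian, is less than $2$. Thus it persists on every connected $C^1$ domain, whatever its shape or topology, and on a regular pentagon, while it is lost at once on a square. On a triangle it fails for every $s\in(1,3/2)$.

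The method comes from the work of Dr\u{a}g\u{a}nescu and Scott~\cite{DS} on finite element matrices having some entries of the wrong sign. They verify a \emph{strong} maximum principle on patches of elements, or macroelements, and use connectivity to make it global. In our setting every patch interacts with its entire complement, so the inequality on a macroelement carries a nonlocal error, similar to the tails in nonlocal Harnack inequalities~\cite{Kassmann}. We remove this error by showing that a direct connection between distant points is much weaker than the sum of their connections through intermediate points. The critical order $2$ has appeared before in two other questions: the integrability of superharmonic functions~\cite{MS}, and the limit of $s$-harmonic functions on cones as $s\to1$ from below~\cite{TTV}. For $s=2$, sign changes caused by right angles are classical~\cite{CD}.

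Section~\ref{sec:problem} formulates the problem and states the classification. The abstract argument is given in Section~\ref{sec:abstract} and is applied in Section~\ref{sec:application} to prove sufficiency. Necessity is proved in Section~\ref{sec:defects}. In Section~\ref{sec:angle} we express the criterion in terms of angles, and Section~\ref{sec:conclusions} contains concluding remarks. One technical proof is deferred to Appendix~\ref{sec:appendix}.

\section{Motivation and problem formulation}
\label{sec:problem}

In this section we define the maximum principles, recall the classical estimates that we use, and state the classification.

Throughout, $\Omega\subset\R^n$, $n\ge2$, is a bounded open set with Lipschitz boundary, and
\[
s=1+\sigma,\qquad 0<\sigma<1/2 .
\]
Functions on $\Omega$ are extended by zero. The positive constants $c$ and $C$, and those implied by $\asymp$, depend only on $\Omega$ unless a subscript indicates otherwise. In particular, they do not depend on $s$.

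\subsection{The model problem and its maximum principles}

Let $\Hs$ be the closure of $C_c^\infty(\Omega)$ in $H^s(\R^n)$. It consists of the functions in $H^s(\R^n)$ that vanish outside $\Omega$~\cite[Section~1.4]{Grisvard}. With $\hat u(\xi)=\int e^{-ix\cdot\xi}u(x)\,dx$, define
\[
\E(u,v)=(2\pi)^{-n}\int_{\R^n}|\xi|^{2s}\,\hat u\,\overline{\hat v}\,d\xi .
\]
This form is coercive on $\Hs$. Hence for every $f$ in the dual space there is a unique $u\in\Hs$ with
\begin{equation}
\label{eq:problem}
\E(u,v)=\langle f,v\rangle,\qquad\forall v\in\Hs .
\end{equation}
We call $u\in\Hs$ a \emph{supersolution} if $\E(u,\psi)=\int_\Omega u\,\Ls\psi\ge0$ for all nonnegative $\psi\in C_c^\infty(\Omega)$.

\begin{definition}
(i) The \emph{weak maximum principle} (wMP) holds for $\Ls$ on $\Omega$ if every supersolution is nonnegative.\\
(ii) The \emph{strong maximum principle} (sMP) holds if every nonzero supersolution has a positive essential infimum on each compact subset of $\Omega$.
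\end{definition}

\begin{remark}
If wMP fails, then there is a nonnegative $f\in C_c^\infty(\Omega)$ whose solution $u_f$ takes negative values. Indeed, suppose that $u_f\ge0$ for all such $f$. By a partition of unity, translation, and mollification, $u_f$ is a limit in $\Hs$ of nonnegative test functions. Thus $\int fu=\E(u,u_f)\ge0$ for every supersolution $u$, and wMP holds.
\end{remark}

The source of the difficulty is visible in the identity
\begin{equation}
\label{eq:power}
\mu^s=\frac1{\Gamma(-s)}\int_0^\infty\bigl(e^{-t\mu}-1+t\mu\bigr)\frac{dt}{t^{1+s}}\quad(\mu\ge0),
\qquad \frac1{\Gamma(-s)}=\frac{s\sigma}{\Gamma(2-s)}\asymp\sigma .
\end{equation}
It implies that, for $\psi\in L^1(\R^n)$ with compact support and $z\notin\operatorname{supp}\psi$,
\begin{equation}
\label{eq:kernel}
\Ls\psi(z)=a_s\int\frac{\psi(w)}{|z-w|^{n+2s}}\,dw,\qquad
a_s=\frac{4^s\,\Gamma(\frac n2+s)}{\pi^{n/2}\,\Gamma(-s)}\asymp\sigma .
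\end{equation}
In matrix language, all the off-diagonal entries of $\Ls$ are positive.

\subsection{Lipschitz domains}
\label{ssec:lipschitz}

Let $r_0=\operatorname{diam}\Omega$, and for $x,y\in\Omega$ put
\[
d(x)=\operatorname{dist}(x,\partial\Omega),\qquad D(x,y)=d(x)+d(y)+|x-y| .
\]
The function $D$ satisfies the triangle inequality, $D\le2r_0$, and $D(x,y)\asymp d(x)+|x-y|$. There is a number $\kappa\in(0,1/2)$ with the following properties.
\begin{itemize}
\item[(G1)] If $x\in\overline\Omega$ and $0<r\le r_0$, then $B(x,r)\cap\Omega$ contains a ball of radius $2\kappa r$.
\item[(G2)] If $Q\in\partial\Omega$ and $r>0$, then $B(Q,r)\setminus\Omega$ contains a ball of radius $\kappa r$.
\end{itemize}

Assume now that $\Omega$ is connected. Let $G$ be the Green function and $\phi>0$ the principal eigenfunction of the Dirichlet Laplacian on $\Omega$. Define
\[
\Phi(x,r)=\sup_{B(x,r)}\phi,\qquad
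H(x,y)=\frac{\phi(x)\,\phi(y)}{\Phi(x,D(x,y))^2}\,D(x,y)^{2-n}.
\]
We use four known facts.
\begin{itemize}
\item[(P1)] $\Phi(x,2r)\le C\Phi(x,r)$ for $x\in\overline\Omega$ and $r>0$, and $\Phi(x,d(x))\le C\phi(x)$ for $x\in\Omega$.
\item[(P2)] There is $\alpha>0$ so that $\phi(x)\le C(d(x)/r)^\alpha\,\Phi(x,r)$ for $d(x)\le r\le2r_0$.
\item[(P3)] $G(x,y)\asymp H(x,y)$ for $|x-y|\ge d(x)/2$.
\item[(P4)] $\phi\in\Hs$ for $s<3/2$.
\end{itemize}

For the first three, fix $y_0\in\Omega$. Intrinsic ultracontractivity~\cite{DaviesSimon} gives
\begin{equation}
\label{eq:phiG}
\phi\asymp\min\{G(\cdot,y_0),1\}.
\end{equation}
Then (P1) is the combination of the Harnack inequality and the Carleson estimate, and (P2) is boundary H\"older continuity; see~\cite{JK82}. For $n\ge3$, (P3) is Bogdan's estimate~\cite{Bogdan}. In the stated range it holds for $n=2$ by the same argument. Namely, the boundary Harnack principle~\cite{JK82}, applied in each variable, reduces it to the case $d(x)\asymp d(y)\asymp|x-y|$. In that case $G(x,y)\asymp|x-y|^{2-n}$ by Harnack chains and (G2). Finally, $\phi\in H^{3/2}(\Omega)\cap H^1_0(\Omega)$ by~\cite[Theorem~B]{JK95}, and extension by zero maps $H^\sigma(\Omega)$ into $H^\sigma(\R^n)$ for $\sigma<1/2$~\cite[Section~1.4]{Grisvard}. Applying this to $\nabla\phi$ gives (P4).

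By (P1) we have $\Phi(x,r)\asymp\Phi(y,r)$ if $x,y\in\overline\Omega$ and $|x-y|\le r$. Consequently $H(x,y)\asymp H(y,x)$. Likewise, if $|y-y'|\le d(y)/2$, then $H(x,y')\asymp H(x,y)$ and $H(y,y')\asymp d(y)^{2-n}$. All these constants are unchanged when $\Omega$ is dilated, which allows us to normalize one length in each proof.

\subsection{The classification}

\begin{definition}
For connected $\Omega$, the \emph{vanishing order} $\lambda(\Omega)$ is the infimum of the numbers $\lambda>0$ for which there is a constant $C_\lambda$ with
\begin{equation}
\label{eq:order}
\Phi(Q,R)\le C_\lambda\,(R/r)^\lambda\,\Phi(Q,r),\qquad\forall Q\in\partial\Omega,\ \ 0<r\le R .
\end{equation}
\end{definition}

\begin{theorem}
\label{thm:main}
Let $\Omega\subset\R^n$, $n\ge2$, be a bounded connected Lipschitz domain. There exists $s_0=s_0(\Omega)>1$ so that the following hold.\\
{\bf (i)} If $\lambda(\Omega)<2$, then sMP holds for every $s\in(1,s_0)$. Moreover, every supersolution satisfies
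\begin{equation}
\label{eq:hopf}
u(x)\ge c\,d(x)^2\,\|u\|_{L^1(\Omega)}\qquad\text{for a.e. }x\in\Omega .
\end{equation}
{\bf (ii)} If $\lambda(\Omega)\ge2$, then wMP fails for every $s\in(1,s_0)$. It also fails for every $s\in(1,3/2)$ with $2s\le\lambda(\Omega)$.
\end{theorem}

On a disconnected Lipschitz set wMP fails for all $s\in(1,3/2)$; see~\cite{AJSloss} or Remark~\ref{rem:disconnected}. Hence Theorem~\ref{thm:main} covers all the remaining cases.

\section{Abstract strong maximum principles}
\label{sec:abstract}

\subsection{From macroelements to the entire domain}

For a kernel $K$ on $\Omega\times\Omega$ we write $KU(x)=\int_\Omega K(x,z)U(z)\,dz$, and we denote the kernel of the operator $K^2$ by $K^{(2)}$. The next result plays the role of the globalization theorem of~\cite{DS}. Its first hypothesis is an approximate strong maximum principle on a set $E(x)$, and its second is a connectivity condition. The first is required only of supersolutions already known to be nonnegative.

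\begin{theorem}
\label{thm:abstract}
Let $K$ be a positive continuous kernel on $\Omega\times\Omega$ whose operator norm on $L^2(\Omega)$ is at most $A$. Assume that to each $x\in\Omega$ there corresponds a measurable set $E(x)\subseteq\Omega$ so that:
\begin{itemize}
\item[\textnormal{(A1)}] every nonnegative supersolution $U$ satisfies
\[
\int_{E(x)}K(x,z)U(z)\,dz\le\frac A2\,U(x)+\frac12\,KU(x)\qquad\text{for a.e. }x\in\Omega;
\]
\item[\textnormal{(A2)}] $K^{(2)}(x,z)\ge16A\,K(x,z)$ for all $x\in\Omega$ and $z\in\Omega\setminus E(x)$.
\end{itemize}
Then sMP holds, and $Ku\le4Au$ for every supersolution $u$.
\end{theorem}

\begin{proof}
First let $U$ be a nonnegative supersolution. We split $KU(x)$ into the integrals over $E(x)$ and its complement. Then (A1) and (A2) give
\begin{equation}
\label{eq:twostep}
KU\le AU+\frac1{8A}K^2U .
\end{equation}
The series $S=\sum_{j\ge1}(2A)^{-j}K^jU$ converges in $L^2(\Omega)$. Applying the positivity preserving operator $\sum_{j\ge0}(2A)^{-j}K^j$ to~\eqref{eq:twostep}, we obtain
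\[
2AS\le A(U+S)+\frac{(2A)^2}{8A}\,S .
\]
Thus $S\le2U$, and the first term of $S$ yields
\begin{equation}
\label{eq:harnack}
KU\le4AU .
\end{equation}
Since $K$ is positive and continuous, either $U=0$ or $U$ has a positive essential infimum on each compact subset of $\Omega$.

Now let $u\ne0$ be any supersolution. Let $U$ be its projection, in the inner product $\E$, onto the closed convex cone of nonnegative functions in $\Hs$. If $\psi\in C_c^\infty(\Omega)$ is nonnegative, then $U+t\psi$ lies in the cone for $t>0$, so
\[
\E(U,\psi)\ge\E(u,\psi)\ge0 .
\]
Hence $U$ is a nonnegative supersolution. If $U$ were zero, then $\E(u,\psi)$ would vanish for all nonnegative test functions, hence for all test functions, contrary to $u\neq0$. By the first part, $U$ is therefore bounded away from zero on compact sets. It follows that for \emph{every} $\psi\in C_c^\infty(\Omega)$ the function $U+t\psi$ lies in the cone when $|t|$ is small. Thus $\E(U-u,\psi)=0$ for all such $\psi$, and $u=U$.
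\end{proof}

Projection onto the cone of nonnegative functions is a familiar substitute for truncation in higher order problems; see~\cite[Chapter~3]{GGS}.

\subsection{The macroelements and their connectivity}

From now on we take
\begin{equation}
\label{eq:K}
K(x,z)=\frac{d(x)^2}{D(x,z)^{n+2}}\asymp\frac{d(x)^2}{(d(x)+|x-z|)^{n+2}} .
\end{equation}
The function $|KU|$ is dominated by a multiple of the Hardy--Littlewood maximal function of $U$, so $K$ is bounded on $L^2(\Omega)$. For $L\ge4$ we define the \emph{macroelement}
\[
E_L(x)=\bigl\{z\in\Omega\ :\ D(x,z)\le L\min\{d(x),d(z)\}\bigr\}.
\]
Its points satisfy $|z-x|\le Ld(x)$ and $d(z)\ge d(x)/L$. If a Whitney decomposition of $\Omega$ is regarded as a mesh, then $E_L(x)$ is essentially a patch of elements around $x$, whose number is bounded in terms of $L$.

\begin{lemma}
\label{lma:connectivity}
If $L\ge4$ and $z\in\Omega\setminus E_L(x)$, then $K^{(2)}(x,z)\ge c\,(\log L)\,K(x,z)$.
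\end{lemma}

\begin{proof}
Write $\{x,z\}=\{p,p'\}$ with $d(p)\le d(p')$, and let $R=D(x,z)>Ld(p)$. Then
\[
K^{(2)}(x,z)=d(x)^2\int_\Omega\frac{d(w)^2\,dw}{D(p,w)^{n+2}\,D(w,p')^{n+2}} .
\]
Consider the radii $r=(4/\kappa)^jd(p)$, $j\ge0$, that do not exceed $R/2$. There are at least $c\log L$ of them. For each, (G1) provides a ball of radius $\kappa r$ in $B(p,r)$ whose points satisfy
\[
\kappa r\le d(w)\le2r,\qquad D(p,w)\le4r,\qquad D(w,p')\le3R .
\]
The first pair of inequalities shows that these balls are disjoint. Each of them contributes at least $cR^{-n-2}$ to the integral.
\end{proof}

\section{Application to the fractional Laplacian}
\label{sec:application}

In this section $\Omega$ is connected. By Lemma~\ref{lma:connectivity}, condition (A2) holds on large macroelements. It remains to verify (A1) with a constant $A$ that does not grow with their size.

Fix a smooth radial function $\zeta\ge0$ of integral one, supported in $\{1/8\le|z|\le1/4\}$. Put
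\[
\zeta_x(z)=d(x)^{-n}\zeta\Bigl(\frac{z-x}{d(x)}\Bigr),\qquad V_x(y)=\int_\Omega G(y,z)\,\zeta_x(z)\,dz .
\]
Outside $B(x,d(x)/2)$ we have $V_x=G(x,\cdot)$ by the mean value property. Inside that ball, $V_x$ is the sum of a harmonic function with boundary values $\asymp d(x)^{2-n}$ and the Green potential of $\zeta_x$ in the ball. The latter lies between $0$ and $Cd(x)^{2-n}$. Decomposing $G(x,\cdot)$ in the same way, we obtain from (P3)
\begin{equation}
\label{eq:V}
V_x\asymp H(x,\cdot)\ \ \text{in }\Omega,\qquad\int_{B(x,d(x)/2)}G(x,z)\,dz\le Cd(x)^2 .
\end{equation}

\subsection{Connection to classical potential theory}

The following lemma concerns only the Laplacian. It is the one place where the hypothesis $\lambda(\Omega)<2$ is used.

\begin{lemma}
\label{lma:theta}
If $\lambda(\Omega)<2$, then there exists $\theta>0$ so that
\begin{equation}
\label{eq:theta}
\theta\int_\Omega G(y,z)K(x,z)\,dz\le\frac12V_x(y),\qquad\forall x,y\in\Omega .
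\end{equation}
\end{lemma}

\begin{proof}
Fix $\lambda<2$ for which~\eqref{eq:order} holds. Using a nearest boundary point and (P1), we get
\begin{equation}
\label{eq:orderint}
\Phi(x,R)\le C(R/r)^\lambda\,\Phi(x,r),\qquad x\in\Omega,\ \ d(x)\le r\le R .
\end{equation}
Given $x$ and $y$, let $R=D(x,y)$. By~\eqref{eq:V} it suffices to prove that
\begin{equation}
\label{eq:goal}
\int_\Omega\frac{G(y,z)}{D(x,z)^{n+2}}\,dz\le C\,\frac{H(x,y)}{d(x)^2}.
\end{equation}
Let $I_1$ and $I_2$ be the parts of this integral where $D(x,z)<R/3$ and $D(x,z)\ge R/3$, respectively.

In the first region $|y-z|\ge d(y)/2$, since otherwise $R\le d(x)+\frac32d(y)+|x-z|\le3D(x,z)$. Moreover, $D(y,z)\asymp R$ there. Hence (P3) gives
\[
G(y,z)\le C\,H(x,y)\,\frac{\phi(z)}{\phi(x)} .
\]
We sum over the shells $r\le D(x,z)<2r$ with $r=2^id(x)$, $i\ge0$. By~\eqref{eq:orderint}, (P1), and $\lambda<2$,
\[
I_1\le C\,\frac{H(x,y)}{\phi(x)}\sum_r\frac{\Phi(x,r)}{r^2}\le C\,\frac{H(x,y)}{d(x)^2}.
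\]

In the second region $R+D(y,z)\le7D(x,z)$. This time we use the shells $r\le D(y,z)<2r$ with $r=2^id(y)$, $i\ge0$. By (P1), (P3), and~\eqref{eq:V}, the integral of $G(y,\cdot)$ over such a shell is at most $C\phi(y)r^2/\Phi(y,r)$. Therefore
\[
I_2\le C\phi(y)\sum_r\frac{r^2}{\Phi(y,r)\,(R+r)^{n+2}}\le C\,\frac{\phi(y)}{\Phi(y,R)\,R^n}.
\]
Here we used~\eqref{eq:orderint} with $\lambda<2$ for $r\le R$, and the monotonicity of $\Phi(y,\cdot)$ for $r>R$. Finally, $\Phi(y,R)\asymp\Phi(x,R)\le C(R/d(x))^2\phi(x)$. So $I_2$ is also bounded by the right-hand side of~\eqref{eq:goal}.
\end{proof}

\subsection{The inequality on a macroelement}

We turn~\eqref{eq:theta} into a compactly supported test function for $\Ls$. The choice $\theta=0$, which is admissible on every connected Lipschitz domain, will be needed in Section~\ref{sec:defects}.

\begin{lemma}
\label{lma:test}
Let $\theta\ge0$ satisfy~\eqref{eq:theta}, and let $L\ge4$ and $\eta>0$. There exists $s_1=s_1(\Omega,L,\eta)>1$ with the following property. For every $x\in\Omega$ there is a nonnegative $\psi\in C_c^\infty(\Omega)$ so that
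\begin{equation}
\label{eq:testlower}
\psi\ge c\,H(x,\cdot)\quad\text{on }E_L(x),
\end{equation}
with $c$ independent of $L$ and $\eta$, and so that for $1<s<s_1$
\begin{equation}
\label{eq:test}
d(x)^{2\sigma}\Ls\psi\le\zeta_x-\frac\theta2K(x,\cdot)\one_{E_L(x)}+\eta K(x,\cdot)\quad\text{in }\Omega .
\end{equation}
\end{lemma}

\begin{proof}
After a dilation we may assume $d(x)=1$. Define
\[
v=V_x-\theta\int_\Omega G(\cdot,z)K(x,z)\,dz .
\]
Then $-\Delta v=\zeta_x-\theta K(x,\cdot)$ and $V_x/2\le v\le V_x$, so $v\asymp H(x,\cdot)$. By (P1) there is $\varepsilon=\varepsilon(\Omega,L)>0$ with $v\ge2\varepsilon$ on $E_{2L}(x)$. By (P2) and $D(x,z)\ge1$,
\[
v(z)\le C\Bigl(\frac{d(x)\,d(z)}{D(x,z)^2}\Bigr)^{\alpha}.
\]
Hence there is $L'=L'(\Omega,L)$ with $v\le\varepsilon$ outside $E_{L'}(x)$.

The function $w=(v-\varepsilon)^+$ is thus supported in $E_{L'}(x)$, is bounded by $C$, and satisfies $w\ge v/2$ on $E_{2L}(x)$. Kato's inequality gives, in the sense of distributions,
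\begin{equation}
\label{eq:kato}
-\Delta w\le\one_{\{v>\varepsilon\}}\,(-\Delta v)\le\zeta_x-\theta K(x,\cdot)\one_{E_{2L}(x)} .
\end{equation}
Let $\psi=w*\rho_\delta$, where $\rho_\delta$ is a standard mollifier of radius
\[
\delta<\min\{1/(8L),1/(2L')\},\qquad(1+2\delta)^{n+2}\le2 .
\]
Then $0\le\psi\in C_c^\infty(\Omega)$. If $z\in E_L(x)$ and $|z'-z|\le\delta$, then $d(z')\ge\frac78d(z)$ and $D(x,z')\le(1+2\delta)D(x,z)$. It follows that
\[
z'\in E_{2L}(x),\qquad K(x,z')\ge\tfrac12K(x,z),\qquad H(x,z')\asymp H(x,z).
\]
This proves~\eqref{eq:testlower}. We also have $\zeta_x*\rho_\delta\le\zeta_x+C\delta K(x,\cdot)$. Fix $\delta$ so that, in addition, $C\delta\le\eta/2$. Mollifying~\eqref{eq:kato}, we obtain
\begin{equation}
\label{eq:testlocal}
-\Delta\psi\le\zeta_x-\frac\theta2K(x,\cdot)\one_{E_L(x)}+\frac\eta2K(x,\cdot)\quad\text{in }\Omega .
\end{equation}

The function $\psi$ is supported in $B(x,L'+1)$, and each of its derivatives is bounded in terms of $\Omega$, $L$, and $\eta$ only. Since $\bigl||\xi|^{2s}-|\xi|^2\bigr|\le C\sigma(1+|\xi|^4)$, Fourier inversion gives $|\Ls\psi+\Delta\psi|\le C_{L,\eta}\,\sigma$ on $\R^n$. For $|z-x|\ge2L'+2$ we use~\eqref{eq:kernel} instead. Together these give
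\[
|\Ls\psi(z)+\Delta\psi(z)|\le C_{L,\eta}\,\sigma\,(1+|z-x|)^{-n-2}.
\]
By~\eqref{eq:K}, the right-hand side is at most $\frac\eta2K(x,z)$ in $\Omega$ when $\sigma$ is small, uniformly in $x$. Adding this to~\eqref{eq:testlocal} proves~\eqref{eq:test}.
\end{proof}

To pass from averages to point values we need an approximate mean value inequality. Its proof is given in Appendix~\ref{sec:appendix}.

\begin{lemma}
\label{lma:mean}
For every $\eta>0$ there exists $s_2=s_2(n,\eta)>1$ so that, for $1<s<s_2$, every nonnegative supersolution $U$ satisfies
\[
U(x)\ge\int_\Omega\zeta_xU-\eta\,KU(x)\qquad\text{for a.e. }x\in\Omega .
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Take $\theta>0$ from Lemma~\ref{lma:theta}, and let $A$ be the larger of $4/\theta$ and the norm of $K$ on $L^2(\Omega)$. By Lemma~\ref{lma:connectivity} we can fix $L$ so that (A2) holds with $E(x)=E_L(x)$. Next put $\eta=\theta/8$ and $s_0=\min\{s_1,s_2,3/2\}$.

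Let $1<s<s_0$, and let $U$ be a nonnegative supersolution. We multiply~\eqref{eq:test} by $U$ and integrate over $\Omega$. The left-hand side is then nonnegative, so Lemma~\ref{lma:mean} gives, for a.e.\ $x$,
\[
\frac\theta2\int_{E_L(x)}K(x,z)U(z)\,dz\le\int_\Omega\zeta_xU+\eta KU(x)\le U(x)+\frac\theta4KU(x).
\]
This implies (A1). Theorem~\ref{thm:abstract} now yields sMP and $u\ge Ku/(4A)$ for every supersolution. Since $K(x,z)\ge(2r_0)^{-n-2}d(x)^2$, we also obtain~\eqref{eq:hopf}.
\end{proof}

\begin{corollary}
If $\lambda(\Omega)<2$ and $1<s<s_0$, then the first Dirichlet eigenvalue of $\Ls$ on $\Omega$ is simple and has a positive eigenfunction.
\end{corollary}

\begin{proof}
The solution operator of~\eqref{eq:problem} is compact, self-adjoint, and positive definite on $L^2(\Omega)$. By sMP it maps nonzero nonnegative functions to positive ones. The Perron--Frobenius theorem~\cite[Theorem~XIII.43]{RS} applies.
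\end{proof}

\section{Defects related to boundary properties}
\label{sec:defects}

In this section we prove Theorem~\ref{thm:main}(ii). We first show that $\Ls\phi$ dominates a nonlocal average of $\phi$. If wMP holds, this limits how fast $\phi$ can vanish at the boundary. Comparison on single balls gives $\lambda(\Omega)<2s$. To exclude $\lambda(\Omega)=2$, which is the case of a square, we again need macroelements.

\subsection{Two auxiliary estimates}

\begin{lemma}
\label{lma:super}
In the sense of distributions on $\Omega$,
\[
\Ls\phi\ge c\,\sigma\,T,\qquad\text{where}\quad T(x)=\int_\Omega\frac{\phi(z)}{D(x,z)^{n+2s}}\,dz .
\]
\end{lemma}

\begin{proof}
We compare $\Ls$ with the $s$th power of the Dirichlet Laplacian, in the spirit of~\cite{MN}. Let $p_t$ and $p_t^\Omega$ be the free and Dirichlet heat kernels, and let $\mu$ be the eigenvalue of $\phi$. Take $0\le\psi\in C_c^\infty(\Omega)$. We apply~\eqref{eq:power} to $|\xi|^2$ and to $\mu$, and use
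\[
\int\nabla\phi\cdot\nabla\psi=\mu\int\phi\psi,\qquad\int_\Omega p^\Omega_t(\cdot,z)\phi(z)\,dz=e^{-t\mu}\phi .
\]
Subtracting the two resulting identities gives
\[
\E(\phi,\psi)-\mu^s\int\phi\psi=\frac1{\Gamma(-s)}\int_0^\infty\!\!\iint(p_t-p_t^\Omega)(x,z)\,\psi(x)\phi(z)\,dx\,dz\,\frac{dt}{t^{1+s}} .
\]
The semigroup property and $p_t^\Omega\le p_t$ imply
\[
(p_t-p_t^\Omega)(x,z)\ge\int_{\R^n\setminus\Omega}p_{t/2}(x,w)\,p_{t/2}(w,z)\,dw\ge0 .
\]
Let $R=D(x,z)$. By (G2), the points outside $\Omega$ within distance $2R$ of both $x$ and $z$ form a set of measure at least $cR^n$. So the last integral is at least $cR^{-n}$ for $R^2\le t\le2R^2$. Integration over this interval proves the lemma.
\end{proof}

\begin{remark}
\label{rem:disconnected}
If $\Omega$ is disconnected, the same proof applies to the principal eigenfunction $\phi$ of one component. Since $T\ge c$ on $\Omega$, the function $\phi-\varepsilon\zeta_x$ is a supersolution for small $\varepsilon>0$. It changes sign when $x$ lies in another component. This recovers the obstruction found in~\cite{AJSloss}.
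\end{remark}

\begin{lemma}
\label{lma:poincare}
For $u\in\Hs$, $Q\in\partial\Omega$, and $r>0$ we have
\[
\|u\|_{L^2(B(Q,r))}\le Cr^s\,\E(u,u)^{1/2}.
\]
\end{lemma}

\begin{proof}
By scaling we may assume $r=1$ and $\E(u,u)=1$. Write $u=u_1+u_2$, where $\hat u_1=\one_{\{|\xi|\le1\}}\hat u$. Then $\|\nabla^2u_1\|_{L^2}\le1$ and $\|u_2\|_{L^2}\le1$. By Poincar\'e's inequality there is an affine function $P$ with $\|u-P\|_{L^2(B(Q,1))}\le C$. By (G2), $u$ vanishes on a ball of radius $\kappa$ in $B(Q,1)$. The norm of $P$ is therefore bounded on that ball, and hence on $B(Q,1)$.
\end{proof}

\subsection{Comparison along a chain of balls}

Let $\Omega$ be connected, and fix $Q\in\partial\Omega$. No constant below depends on $Q$. Put $q=\kappa/4$ and $r_j=q^jr_0$ for $j\ge0$. By (G1) there are points $x_j$ with $B(x_j,2\kappa r_j)\subseteq\Omega\cap B(Q,r_j)$. We abbreviate
\[
B_j=B(x_j,d(x_j)/4),\qquad\zeta_j=\zeta_{x_j},\qquad\Phi_j=\Phi(Q,r_j).
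\]
On $B_j\subset B(Q,2r_j)$ we have $\kappa r_j\le d\le2r_j$, so these balls are disjoint. By (P1), $\phi\asymp\Phi_j$ on $B_j$. Let $W_j$ be the solution of~\eqref{eq:problem} with $f=\zeta_j$.

\begin{lemma}
\label{lma:chain}
There are numbers $\bar s(N)\in(1,3/2]$, $N=1,2,\dots$, depending only on $\Omega$ and $N$, with $\bar s(1)=3/2$ and the following property. If $1<s<\bar s(N)$ and wMP holds, then
\begin{equation}
\label{eq:chain}
\int_\Omega\zeta_kW_j\ge c\,r_j^{2s-n}\,\frac{\Phi_k}{\Phi_j}\qquad\text{for }0\le j\le k<j+N,
\end{equation}
where $c$ does not depend on $N$.
\end{lemma}

\begin{proof}
For $N=1$ we have $j=k$, and the Cauchy--Schwarz inequality gives
\[
\int\zeta_kW_k=\E(W_k,W_k)\ge\frac{\E(W_k,\zeta_k)^2}{\E(\zeta_k,\zeta_k)}=\frac{\|\zeta_k\|_{L^2}^4}{\E(\zeta_k,\zeta_k)}\ge c\,r_k^{2s-n}.
\]

Let $N\ge2$. For $z\in B_j$ we have $D(x_k,z)\asymp r_j$, and therefore
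\[
H(x_k,z)\asymp r_j^{2-n}\,\Phi_k/\Phi_j ,
\]
with constants independent of $N$. Moreover, $B_j\subseteq E_L(x_k)$ for some $L=L(\Omega,N)$. Apply Lemma~\ref{lma:test} at $x_k$ with $\theta=0$, this $L$, and a number $\eta$ to be chosen. Assume that $s<s_1$ and $q^{2\sigma N}\ge1/2$, so that $d(x_k)^{2\sigma}\ge cr_j^{2\sigma}$. By wMP we have $W_j\ge0$. Multiplying~\eqref{eq:test} by $W_j$, integrating, and using~\eqref{eq:testlower}, we get
\begin{equation}
\label{eq:chainerror}
c\,r_j^{2s-n}\,\frac{\Phi_k}{\Phi_j}\le d(x_k)^{2\sigma}\int\psi\,\zeta_j\le\int\zeta_kW_j+\eta\,KW_j(x_k).
\end{equation}

It remains to bound the last term. From $\E(W_j,W_j)=\int\zeta_jW_j$ and Lemma~\ref{lma:poincare} we obtain $\E(W_j,W_j)^{1/2}\le Cr_j^{s-n/2}$. Applying that lemma again with the radii $r=2^ir_k$, $i\ge0$, gives
\[
KW_j(x_k)\le C\sum_r\frac{r_k^2}{r^{n+2}}\int_{B(Q,r)}W_j\le C\sum_r\frac{r_k^2}{r^2}\,(r\,r_j)^{s-n/2}\le C_N\,r_j^{2s-n}.
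\]
The series converges because $s-n/2-2\le-3/2$. By (P1), $\Phi_k/\Phi_j\ge c_N$. Hence we can choose $\eta=\eta(\Omega,N)$ so that the last term in~\eqref{eq:chainerror} is at most half of the left-hand side. This choice determines $\bar s(N)$ and proves~\eqref{eq:chain}.
\end{proof}

\begin{theorem}
\label{thm:necessary}
There exists $c_*=c_*(\Omega)>0$ so that the following holds for all $N\ge1$. If wMP holds for some $s\in(1,\bar s(N))$, then
\[
\lambda(\Omega)\le2s-c_*N\sigma .
\]
\end{theorem}

\begin{proof}
Put $b_j=\Phi_jr_j^{-2s}$ and $t_j=b_0+\dots+b_j$. If $x\in B_j$, $z\in B_i$, and $i\le j$, then $D(x,z)\le Cr_i$. Hence $T\ge ct_j$ on $B_j$. Let $J=\{k-N+1,\dots,k\}$, where $k\ge N-1$. Since $r_j^n\zeta_j\le C\one_{B_j}$, Lemma~\ref{lma:super} and (P4) show that
\[
\phi-c\,\sigma\sum_{j\in J}t_j\,r_j^n\,W_j
\]
is a supersolution for a suitable $c>0$. By wMP it is nonnegative. We integrate it against $\zeta_k$ and use~\eqref{eq:chain} together with $\int\zeta_k\phi\le C\Phi_k$. The result is
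\begin{equation}
\label{eq:window}
\sum_{j\in J}\frac{t_j}{b_j}\le\frac{C_*}\sigma ,
\end{equation}
where $C_*$ depends only on $\Omega$.

Every index belongs to some such set $J$, so $b_k\ge\sigma t_k/C_*$ for all $k$. Furthermore, for $k\ge N$, the Cauchy--Schwarz inequality and~\eqref{eq:window} give
\[
\log\frac{t_k}{t_{k-N}}=-\sum_{j\in J}\log\Bigl(1-\frac{b_j}{t_j}\Bigr)\ge\sum_{j\in J}\frac{b_j}{t_j}\ge\frac{\sigma N^2}{C_*}.
\]
Iterating this inequality and using $t_j\ge b_j$, we find that for all $0\le j\le k$
\[
b_k\ge\frac\sigma{C_*}\exp\Bigl(\frac{\sigma N(k-j-N)}{C_*}\Bigr)\,b_j .
\]
With $c_*=(C_*\log(1/q))^{-1}$ this reads
\[
\Phi_j\le C_{N,s}\,(r_j/r_k)^{2s-c_*N\sigma}\,\Phi_k .
\]
The exponent is positive because $\Phi_k\to0$. The function $\Phi(Q,\cdot)$ is nondecreasing, and it is constant on $[r_0,\infty)$. So~\eqref{eq:order} holds with this exponent, uniformly in $Q$.
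\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Choose $N$ with $c_*N\ge3$, and let $s_0=\bar s(N)$. If wMP holds for some $s\in(1,s_0)$, then Theorem~\ref{thm:necessary} gives $\lambda(\Omega)\le2-\sigma<2$. If wMP holds for some $s\in(1,3/2)$, then the choice $N=1$ gives $\lambda(\Omega)<2s$.
\end{proof}

\section{The angle condition}
\label{sec:angle}

In this section we evaluate the criterion on concrete domains. For an open convex cone $\cone\ne\R^n$ with vertex at the origin, let $\gamma(\cone)>0$ be the degree of the positive homogeneous harmonic function that vanishes on $\partial\cone$. Then $\gamma(\gamma+n-2)$ is the first Dirichlet eigenvalue of the spherical section of $\cone$. In particular, $\gamma$ decreases strictly when the cone is enlarged.

\begin{lemma}
\label{lma:cones}
Let $\Omega$ be connected, and let $\ell>0$.\\
\textnormal{(i)} Let $\cone_1,\dots,\cone_m$ be open convex cones. If every $Q\in\partial\Omega$ is the vertex of a congruent copy of some $\cone_i\cap B(0,\ell)$ contained in $\Omega$, then $\lambda(\Omega)\le\max_i\gamma(\cone_i)$.\\
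\textnormal{(ii)} If $\Omega\cap B(Q,\ell)\subseteq Q+\cone$ for some $Q\in\partial\Omega$, then $\lambda(\Omega)\ge\gamma(\cone)$.
\end{lemma}

\begin{proof}
We may assume $Q=0$. For (i), let $\cone$ be the cone at $Q$. Choose a unit vector $e$ and $a\in(0,1/4)$ with $B(e,2a)\subseteq\cone$. Let $h$ be harmonic in $(\cone\cap B(0,2))\setminus\overline B(e,a)$, equal to $1$ on $\partial B(e,a)$ and to $0$ on the rest of the boundary. The boundary Harnack principle gives $h(te)\ge ct^{\gamma(\cone)}$ for $0<t\le1/2$.

Let $R\le\ell/2$. By (P1) we have $\phi\ge c\,\Phi(Q,R)$ on $B(Re,aR)$. Since $\phi$ is superharmonic, $\phi\ge c\,\Phi(Q,R)\,h(\cdot/R)$. Evaluation at $re/2$ yields~\eqref{eq:order} with exponent $\gamma(\cone)$. Larger values of $R$ are covered by (P1), because $\Phi(Q,\cdot)$ is constant on $[r_0,\infty)$.

For (ii), decrease $\ell$ so that $|y_0|>2\ell$. In $\Omega\cap B(0,\ell)$, the function $G(\cdot,y_0)$ is at most a multiple of the harmonic measure of $\cone\cap\partial B(0,\ell)$ in $\cone\cap B(0,\ell)$. The boundary Harnack principle and~\eqref{eq:phiG} give $\Phi(Q,r)\le Cr^{\gamma(\cone)}$ for small $r$. On the other hand,~\eqref{eq:order} implies $\Phi(Q,r)\ge c_\lambda r^\lambda$. Hence $\lambda\ge\gamma(\cone)$.
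\end{proof}

\begin{theorem}
\label{thm:angle}
Let $\Omega$ be a bounded connected Lipschitz domain.\\
{\bf (i)} If $\Omega$ is of class $C^1$, then sMP holds for all $s>1$ close to $1$. The same is true if every boundary point is the vertex of an interior circular cone of fixed height and fixed half-aperture greater than $\arccos(1/\sqrt n)$.\\
{\bf (ii)} Let $\Omega\subset\R^2$ be a polygon with smallest interior angle $\omega$. If $\omega>\pi/2$, then sMP holds for all $s>1$ close to $1$. If $\omega\le\pi/2$, then wMP fails for all $s>1$ close to $1$.
\end{theorem}

\begin{proof}
The harmonic polynomial $nx_n^2-|x|^2$ shows that the circular cone of half-aperture $\arccos(1/\sqrt n)$ has $\gamma=2$. Wider cones have $\gamma<2$, and a $C^1$ domain admits interior cones of every half-aperture less than $\pi/2$. Thus (i) follows from Lemma~\ref{lma:cones}(i) and Theorem~\ref{thm:main}.

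For (ii), note that $\omega<\pi$ and that a sector of opening $\omega$ has $\gamma=\pi/\omega$. Every boundary point is the vertex of such a sector, of fixed radius, contained in $\Omega$. Near the vertex with angle $\omega$, the polygon coincides with that sector. Lemma~\ref{lma:cones} gives $\lambda(\Omega)=\pi/\omega$, and Theorem~\ref{thm:main} applies.
\end{proof}

The aperture in (i) cannot be lowered. By Lemma~\ref{lma:cones}(ii), a single conical point with the critical aperture makes wMP fail for all $s>1$ close to $1$.

\begin{example}
Every triangle has $\omega\le\pi/3$, hence $\lambda(\Omega)\ge3$. By Theorem~\ref{thm:main}(ii), wMP fails on every triangle for every $s\in(1,3/2)$. On a regular polygon the maximum principle persists beyond $s=1$ if and only if there are at least five sides.
\end{example}

\begin{example}
A box, or a right circular cylinder, lies inside a right dihedral wedge whose edge meets its boundary. The wedge $\{x_1>0,\ x_2>0\}$ carries the harmonic function $x_1x_2$, so $\lambda(\Omega)\ge2$. On these domains wMP fails for all $s>1$ close to $1$.
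\end{example}

\begin{example}
Let $\Omega$ be a convex polytope, with tangent cone $\cone_v$ at the vertex $v$. Each $Q\in\partial\Omega$ is a convex combination of vertices in which some $v$ has weight at least $1/(n+1)$. Then $Q+(\Omega-v)/(n+1)\subseteq\Omega$, and Lemma~\ref{lma:cones} gives $\lambda(\Omega)=\max_v\gamma(\cone_v)$. Thus the maximum principle persists beyond $s=1$ if and only if the spherical section of every $\cone_v$ has first Dirichlet eigenvalue less than $2n$.
\end{example}

\section{Conclusions}
\label{sec:conclusions}

On a bounded Lipschitz set, the maximum principle for $\Ls$ persists beyond $s=1$ exactly when the set is connected and $\lambda(\Omega)<2$. Macroelements enter both halves of the proof. When $\lambda(\Omega)<2$, their size makes the distant interactions of the wrong sign negligible. When $\lambda(\Omega)=2$, it produces the factor $N$ in Theorem~\ref{thm:necessary}, which outweighs the difference between $2s$ and $2$.

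We have not determined the best value of $s_0$. We also do not know whether, on a fixed domain, the exponents $s\in(1,2)$ for which the principle holds form an interval, or whether it fails on a square for all of them.

\appendix
\section{The proof of Lemma~\ref{lma:mean}}
\label{sec:appendix}

We test with a truncated fundamental solution. To treat $n=2$ together with the other dimensions, we truncate its gradient. For $1\le s\le5/4$ let
\[
Y_s(z)=-\beta_s\,|z|^{2s-n-2}z,\qquad\beta_s=\frac{2\,\Gamma(\frac n2+1-s)}{4^s\,\pi^{n/2}\,\Gamma(s)}>0 .
\]
This vector field is locally integrable, and its Fourier transform is the locally integrable function $i\xi|\xi|^{-2s}$. Define
\[
\chi(t)=\int_{|z|>t}\zeta(z)\,dz,\qquad F_s(z)=\beta_s\int_{|z|}^\infty t^{2s-n-1}\chi(t)\,dt .
\]
Then $F_s$ is nonnegative and supported in $\overline B(0,1/4)$, and $\nabla F_s=\chi(|z|)Y_s$. As $s\to1$ we have $F_s\to F_1$ in $L^1(\R^n)$. Since $1/\beta_1$ is the area of the unit sphere, $-\Delta F_1=\delta_0-\zeta$, where $\delta_0$ is the Dirac mass at the origin.

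Define the distribution $g_s$ by
\[
\Ls F_s=\delta_0-g_s,\qquad\text{that is,}\qquad\hat g_s=1-|\xi|^{2s}\hat F_s .
\]
We claim that
\begin{equation}
\label{eq:gs}
|g_s(z)-\zeta(z)|\le\varepsilon(s)\,(1+|z|)^{-n-2},\qquad\text{with }\varepsilon(s)\to0\text{ as }s\to1 .
\end{equation}
The functions $\hat g_s$ converge pointwise to $\hat\zeta$ and are uniformly bounded for $|\xi|\le1$. To treat large $\xi$, consider the smooth field
\[
Z_s=Y_s-\nabla F_s=(1-\chi(|z|))\,Y_s,\qquad\hat Z_s=i\xi|\xi|^{-2s}\,\hat g_s .
\]
The fields $\Delta^{n+1}Z_s$ are bounded in $L^1(\R^n)$, uniformly in $s$. Hence
\[
|\hat g_s(\xi)|=|\xi|^{2s-1}|\hat Z_s(\xi)|\le C|\xi|^{-2n}\qquad\text{for }|\xi|\ge1 .
\]
By dominated convergence, $\hat g_s\to\hat\zeta$ in $L^1(\R^n)$. So $g_s$ is continuous and $g_s\to\zeta$ uniformly. For $|z|\ge1$ we have $\zeta(z)=0$, and~\eqref{eq:kernel} gives $|g_s(z)|\le C\sigma|z|^{-n-2}$. This proves~\eqref{eq:gs}.

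Now let $x\in\Omega$ be a Lebesgue point of the nonnegative supersolution $U$. After a translation and a dilation we may assume $x=0$ and $d(x)=1$. For small $\delta$, the function $F_s*\rho_\delta$ is a nonnegative element of $C_c^\infty(\Omega)$. Therefore
\[
0\le\int U\,\Ls(F_s*\rho_\delta)=\int U\rho_\delta-\int U\,(g_s*\rho_\delta).
\]
Letting $\delta\to0$ and using~\eqref{eq:gs} and~\eqref{eq:K}, we obtain
\[
U(x)\ge\int Ug_s\ge\int\zeta_xU-2^{n+2}\varepsilon(s)\,KU(x).
\]
It remains to choose $s_2$ so that $2^{n+2}\varepsilon(s)\le\eta$ for $1<s<s_2$. \qed

\end{document}
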